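# Minimum drag in Stokes flow via distributed shape derivative and duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pironneau predicted in 1973 that the body of given volume with least drag in Stokes flow has constant surface vorticity and ends in two cones of opening 120°. His argument assumes that an optimal body exists and that its shape is known to be regular. In this paper we prove the prediction for bodies of revolution, with no assumption of regularity. We show that an optimal body exists, that it is fore-aft symmetric with a smooth monotone profile, and that both ends are asymptotic to cones of opening 120°. Existence and symmetry follow from a dual problem for Newtonian potentials in five dimensions. The ends are treated with a tensor representation of the distributed shape derivative, which is valid at singular points and yields a monotonicity formula.

## Introduction

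In 1973 Pironneau [16] asked which body of given volume offers the least resistance to a slow viscous flow. He computed the shape derivative of the drag and found that the vorticity must have constant modulus on an optimal surface. A local expansion then led him to a body of revolution resembling a rugby ball, with conical ends of opening 120°. Bourot [4] computed this profile, whose drag is about 0.954 times that of the sphere of equal volume. Richardson [17] found an explicit candidate for the planar analogue.

These arguments start from the boundary expression of the shape derivative. They presuppose an optimal body with a regular surface, and the angle is obtained by assuming that the ends are conical. The problem is of fourth order, so the usual comparison and symmetrization methods do not apply directly.

The closest rigorous work is that of Lamboley and Nahon [13], who prove partial regularity for a planar fourth order free boundary problem. They describe Pironneau's body as conjectural and leave the axisymmetric drag problem for future work. An existence theory under the different, Navier, boundary condition is given in [6]. To our knowledge, the existence, the symmetry and the conical ends of the optimal no-slip body had not been proved.

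In this paper we prove all three among bodies of revolution, that is, among compact connected axisymmetric sets that meet the axis. We do not compare with bodies that lack axial symmetry.

For the ends we use the idea of Laurain and Sturm [14]. One transports the functional to a fixed configuration before differentiating it, and obtains a volume integral of tensors against the derivatives of the deformation. This distributed shape derivative needs no boundary regularity, and its tensors satisfy an equilibrium equation. We apply it across an end about which nothing is known in advance. In logarithmic variables the equilibrium equation becomes a monotonicity formula, which forces the end to be a cone. Formulas of this type go back to Weiss [18]; for the planar bilaplacian they were found in [8] and developed in [13].

The second ingredient is a dual problem. The passage from axisymmetric Stokes flow to five dimensions is classical [15]. We show that, after this passage, minimizing the drag amounts to maximizing the $L^2$ norm of a Newtonian potential under a pointwise constraint. This restores the maximum principle and makes polarization [5] available.

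In Section 1 we state the main result and pass to five dimensions. In Section 2 we solve the dual problem and derive the state and adjoint equations. In Section 3 we prove symmetry, and in Section 4 the smoothness of the profile. In Section 5 we compute the distributed shape derivative and determine the ends. Section 6 returns to the drag.

## 1 The minimum drag problem revisited

### 1.1 Problem statement

**Definition 1.1.** A *body of revolution* is a compact connected set $K\subset\mathbf R^3$ of positive volume that is invariant under rotations about the $x_3$-axis and meets this axis. Its *drag* is
$$\mathcal D(K):=\inf\Big\{\int_{\mathbf R^3}|\nabla v|^2:\ v\in \dot H^1(\mathbf R^3,\mathbf R^3),\ \operatorname{div}v=0,\ v=e_3\text{ near }K\Big\}.$$

For a Lipschitz body this is the force needed to move $K$ at unit speed along its axis through a fluid of unit viscosity. Minimizing sequences converge to the Stokes velocity.

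**Theorem 1.2.** The drag attains its minimum among bodies of revolution of any given volume. Up to a translation along the axis and a null set, every minimizer coincides with a minimizer of the form
$$K^*=\Big\{|x_3|\le \ell,\ \sqrt{x_1^2+x_2^2}\le\rho(x_3)\Big\}$$
with the following properties.

(a) The profile $\rho$ is even and continuous on $[-\ell,\ell]$, positive and $C^\infty$ on $(-\ell,\ell)$, and $\rho'<0$ on $(0,\ell)$.

(b) The Stokes velocity satisfies $|\operatorname{curl}v|^2=\mathcal D(K^*)/(3|K^*|)$ on $\partial K^*$ away from the two ends. In the fluid, $|\operatorname{curl}v|^2$ is strictly smaller.

(c) Both ends are conical, with opening $120^\circ$:
$$\lim_{|z|\nearrow\ell}\frac{\rho(z)}{\ell-|z|}=\sqrt3 .$$

**Remark 1.3.** Competitors may have arbitrarily rough boundaries, cavities or overhangs. Rings that do not meet the axis are not admitted. We do not prove that the minimizer is unique or convex.

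### 1.2 Reduction to five dimensions

We write $x=(y,z)\in\mathbf R^4\times\mathbf R$ and $r=|y|$, and call $\{y=0\}$ the axis. Set
$$G(x):=\frac1{8\pi^2|x|^3},\qquad w(x):=\frac1r,\qquad V(K):=\int_Kw^2,\qquad E(\varphi):=\int_{\mathbf R^5}(\Delta\varphi)^2 .$$
Thus $-\Delta G=\delta_0$, and we write $Gf$ for $G*f$. The weight $w$ belongs to $L^3_{\rm loc}(\mathbf R^5)$ and is superharmonic, with $-\Delta w=r^{-3}$. In particular, a harmonic function can agree with $w$ only on a null set.

For a body of revolution $K$, let $\widetilde K\subset\mathbf R^5$ be the set with the same meridian section. Then $V(\widetilde K)=\pi|K|$.

**Lemma 1.4.** The quantity $4\pi\mathcal D(K)$ is the infimum of $\int f^2$ over all $f=f(r,z)\in L^2(\mathbf R^5)$ such that $Gf=1$ near $\widetilde K$. The velocity associated with $f$ satisfies $|\operatorname{curl}v|=r|f|/2$.

*Proof.* For $\varphi=Gf$, regarded as a function of the cylindrical coordinates $(r,z)$ of $\mathbf R^3$, put
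$$v_\varphi:=\tfrac12\operatorname{curl}(r\varphi\, e_\theta)=-\tfrac12r\varphi_z\,e_r+(\varphi+\tfrac12r\varphi_r)\,e_3 .$$
Then $\operatorname{div}v_\varphi=0$ and $\operatorname{curl}v_\varphi=\frac12rf\,e_\theta$. Therefore
$$4\pi\int_{\mathbf R^3}|\nabla v_\varphi|^2=\int_{\mathbf R^5}f^2 .$$
This is a direct computation for smooth compactly supported $f$, and it extends by density. If $\varphi=1$ near $\widetilde K$, then $v_\varphi=e_3$ near $K$.

Conversely, let $v$ be admissible in Definition 1.1. Averaging over the orthogonal maps that fix $e_3$ preserves admissibility and does not increase the energy. The averaged field has azimuthal curl, so it equals $v_\varphi$ for some $f\in L^2(\mathbf R^5)$. Near $\widetilde K$ we have $f=0$, so $\varphi$ is continuous there. The condition $v_\varphi=e_3$ says that $r^2(1-\varphi)$ is locally constant. Since $\widetilde K$ is connected and meets the axis, the constant is zero. ∎

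## 2 Optimal bodies via a dual problem

### 2.1 Definition and properties

**Definition 2.1.** Let $\mathcal P$ be the convex set of finite nonnegative measures $\mu$ on $\mathbf R^5$ such that $G\mu\le w$. Put
$$m(\mu):=\mu(\mathbf R^5),\qquad N(\mu):=\int(G\mu)^2,\qquad M:=\sup_{\mu\in\mathcal P\setminus\{0\}}\frac{N(\mu)^2}{m(\mu)^3}.$$

The dilation $G\mu\mapsto\lambda^{-1}G\mu(\cdot/\lambda)$ preserves $\mathcal P$. It multiplies $m$ by $\lambda^2$ and $N$ by $\lambda^3$, so it leaves the quotient unchanged.

**Proposition 2.2.** The supremum $M$ is finite and attained.

*Proof.* We have $N(\mu)=\int\Gamma*\mu\,d\mu$, where $\Gamma=G*G=(16\pi^2|x|)^{-1}$. Evaluating $G\mu\le w$ at the point of $\partial B_s(x)$ farthest from the axis gives
$$\mu(B_s(x))\le \frac{Cs^3}{s+r(x)},\qquad\text{hence}\qquad\int_{B_\varepsilon(x)}\Gamma(x-x')\,d\mu(x')\le C\varepsilon. \tag{2.1}$$
It follows that $\Gamma*\mu$ is continuous, tends to zero at infinity, and is bounded by $C\sqrt{m(\mu)}$. Thus $M<\infty$.

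We use the concentration-compactness argument of P.-L. Lions. Take a maximizing sequence with $m(\mu_j)=1$. By (2.1), for $\varepsilon<R$,
$$N(\mu_j)\le C\varepsilon+C\varepsilon^{-1}\sup_x\mu_j(B_R(x))+C/R .$$
Hence there are $R,c>0$ and points $x_j$ with $\mu_j(B_R(x_j))\ge c$ for large $j$. By (2.1) the numbers $r(x_j)$ are bounded. After translating along the axis and passing to a subsequence, $\mu_j$ converges vaguely to a measure $\mu$ of mass $a\in(0,1]$. By lower semicontinuity, $\mu\in\mathcal P$.

Choose $R_j\to\infty$ so slowly that $\mu_j(B_{R_j})$ and $\mu_j(B_{2R_j})$ both tend to $a$. The restrictions of $\mu_j$ to $B_{R_j}$ and to the complement of $B_{2R_j}$ belong to $\mathcal P$, and their mutual energy is $O(1/R_j)$. The remaining part contributes $o(1)$, because $\Gamma*\mu_j\le C$. Therefore
$$\sqrt M\le\sqrt M\,\big(a^{3/2}+(1-a)^{3/2}\big),$$
which forces $a=1$. The sequence is thus tight. Truncating $\Gamma$ and using (2.1), we get $N(\mu_j)\to N(\mu)$. ∎

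We recall the balayage of $w$ onto a compact set $K\subset\mathbf R^5$; see [2, Chapter 5]. There is a least nonnegative superharmonic function $\zeta_K$ such that $\zeta_K\ge w$ on $K$ outside a polar set. It satisfies $\zeta_K\le w$, with equality on $K$ outside a polar set. It is the potential $G\mu_K$ of a finite measure supported in $K$. In particular $\mu_K\in\mathcal P$.

From now on, $\kappa:=256/(27M^2)$.

**Lemma 2.3.** Let $K\subset\mathbf R^5$ be compact with $V:=V(K)>0$, and write $m=m(\mu_K)$, $N=N(\mu_K)$.

(a) We have $m^2/(N-V)\ge(\kappa V)^{1/3}$. Equality holds if and only if $\mu_K$ attains $M$ and $N=4V$.

(b) Suppose that $f\in L^2(\mathbf R^5)$ vanishes a.e. on $K$ and that $\int\zeta_Kf\ge m$. Then $\int f^2\ge m^2/(N-V)$.

(c) If in addition $\int f^2=(\kappa V)^{1/3}=3V$, then $\int\zeta_Kf=m$ and $f=\zeta_K$ a.e. outside $K$.

*Proof.* Part (a) follows from $N^2\le Mm^3$ and $(N-V)^3V\le27N^4/256$. The latter is an equality only for $N=4V$.

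Since $\int_{K^c}\zeta_K^2=N-V$, part (b) is the Cauchy–Schwarz inequality on $K^c$.

In (c) all these inequalities are equalities. So $f=\lambda\zeta_K$ on $K^c$ for some $\lambda>0$, and $\lambda^2(N-V)=3V=N-V$ gives $\lambda=1$. ∎

By Fubini's theorem, $\int\zeta_Kf=\int Gf\,d\mu_K$. The condition $\int\zeta_Kf\ge m$ therefore holds whenever $Gf=1$ on $K$.

### 2.2 State and adjoint equations

We call a maximizer $\mu$ *normalized* if $4m(\mu)=3N(\mu)$. Every maximizer can be normalized by a dilation.

**Proposition 2.4.** Let $\mu$ be a normalized maximizer and $\zeta:=G\mu$. There is a continuous function $\varphi\in W^{2,3}_{\rm loc}(\mathbf R^5)$, tending to zero at infinity, such that
$$0<\varphi\le1,\qquad\varphi=Gf,\qquad f=\zeta\chi_{\Lambda^c},\qquad\Lambda:=\{\varphi=1\}. \tag{2.2}$$
Moreover,
$$E(\varphi)=3V(\Lambda)=(\kappa V(\Lambda))^{1/3},\qquad N(\mu)=4V(\Lambda). \tag{2.3}$$
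Finally, $\zeta=\zeta_K$ for every compact $K\subset\Lambda$ with $|\Lambda\setminus K|=0$.

*Proof.* The function $g:=G\zeta-1=\Gamma*\mu-1$ is continuous, belongs to $W^{2,3}_{\rm loc}$, and is negative outside a compact set. Let $W$ minimize the Dirichlet integral among functions in $\dot H^1(\mathbf R^5)$ that lie above $g$. The Lewy–Stampacchia inequality gives $0\le-\Delta W\le\zeta$. Hence $W\in W^{2,3}_{\rm loc}$, and $-\Delta W=\zeta\chi_{\{W=g\}}$ a.e. The function $\varphi: = G\zeta-W$ satisfies (2.2), and $\Lambda$ is compact.

Let $\tilde\mu\in\mathcal P$ and $\tilde\zeta=G\tilde\mu$. We differentiate $2\log N-3\log m$ along the segment from $\mu$ to $\tilde\mu$ and use the normalization. This gives
$$\int\zeta(\tilde\zeta-\zeta)\le m(\tilde\mu)-m(\mu).$$
Thus $\mu$ maximizes over $\mathcal P$ the linear functional
$$L(\tilde\mu):=\int\zeta\tilde\zeta-m(\tilde\mu)=\int_\Lambda\zeta\tilde\zeta-\int(1-\varphi)\,d\tilde\mu .$$
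The last expression is at most $\int_\Lambda\zeta w$, and this value is attained by $\mu_\Lambda$. It is therefore attained by $\mu$. Consequently $\zeta=w$ a.e. on $\Lambda$, and $\mu$ is supported in $\Lambda$.

It follows that
$$E(\varphi)=\int\zeta f=\int\varphi\,d\mu=m(\mu),\qquad V(\Lambda)=N(\mu)-E(\varphi)=m(\mu)/3 .$$
Since $\kappa=256m^6/(27N^4)=3m^2$, we obtain (2.3).

For $K$ as in the statement, Lemma 2.3(c) gives $\zeta_K=f=\zeta$ a.e. outside $\Lambda$. On $\Lambda$ both functions equal $w$ a.e. ∎

The function $\varphi$ is the state, and $\zeta$ plays the role of the adjoint state. In Sections 3–5 we fix $\mu,\zeta,\varphi,f,\Lambda$ as in Proposition 2.4. Lemma 2.3 gives the following minimality property.

**Corollary 2.5.** If $\tilde\varphi\in W^{2,3}_{\rm loc}$ is continuous and $\tilde\varphi-\varphi$ has compact support, then
$$E(\tilde\varphi)^3\ge\kappa V(\{\tilde\varphi=1\}).$$
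Equality holds for $\tilde\varphi=\varphi$.

## 3 Symmetry

Let $H$ be an open half-space and $\sigma$ the reflection in $\partial H$. We call $H$ *admissible* if $w\ge w\circ\sigma$ in $H$. We use two families of admissible half-spaces:

- the sets $\{y\cdot e<\tau\}$ with $|e|=1$ and $\tau>0$, for which $w>w\circ\sigma$ in $H$;
- the half-spaces bounded by $\{z=\tau\}$, for which $w=w\circ\sigma$.

**Lemma 3.1.** Let $H$ be admissible and let $K$ be compact with $\sigma(K\setminus H)\subset K$. Then $\zeta_K\ge\zeta_K\circ\sigma$ in $H$.

*Proof.* Define $\zeta'$ as $\zeta_K$ on $\overline H$ and as $\min(\zeta_K,\zeta_K\circ\sigma)$ elsewhere. It is lower semicontinuous and superharmonic off $\partial H$. It also has the super-mean-value property on $\partial H$, because $\zeta'\le\zeta_K$ with equality there. The hypotheses give $\zeta'\ge w$ on $K$ outside a polar set. By minimality, $\zeta'\ge\zeta_K$. ∎

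Let $H$ be admissible and put $d:=\varphi-\varphi\circ\sigma$ in $H$. We define $\varphi^H$ and $f^H$ by exchanging the values of $\varphi$, respectively $f$, at $x$ and $\sigma x$ whenever $x\in H$ and $d(x)<0$. Put
$$\Lambda^H:=\{\varphi^H=1\},\qquad\tilde\zeta:=\zeta_{\Lambda^H},\qquad h:=\tilde\zeta-\tilde\zeta\circ\sigma .$$
Lemma 3.1 gives $h\ge0$ in $H$. By Kato's inequality,
$$2\nu:=\Delta|d|+f^H-f^H\circ\sigma \tag{3.1}$$
is a nonnegative measure in $H$.

**Lemma 3.2.** We have $V(\Lambda^H)=V(\Lambda)$ and $\int_Hh\,d\nu=0$. Moreover $f^H=\tilde\zeta$ a.e. outside $\Lambda^H$.

*Proof.* The function $D:=Gf^H-\varphi^H$ is continuous, odd under $\sigma$, and tends to zero at infinity. It satisfies $-\Delta D=\nu$ in $H$. So in $H$ it is the Green potential of $\nu$. As this potential is bounded, $\nu$ does not charge the axis, which is polar.

With $\tilde\mu:=\mu_{\Lambda^H}$, Fubini's theorem gives
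$$\int\tilde\zeta f^H=\int(\varphi^H+D)\,d\tilde\mu=m(\tilde\mu)+\int_Hh\,d\nu\ \ge\ m(\tilde\mu).$$
Also $f^H=0$ on $\Lambda^H$, and $\int(f^H)^2=E(\varphi)$. Lemma 2.3(a),(b) and (2.3) now give $V(\Lambda^H)\le V(\Lambda)$. The reverse inequality holds because $H$ is admissible. The other claims follow from Lemma 2.3(c). ∎

**Proposition 3.3.** After a translation along the axis, $\varphi$ and $\zeta$ depend only on $r$ and $|z|$, and are nonincreasing in each of these variables.

*Proof.* *The variable $y$.* Let $H=\{y\cdot e<\tau\}$ with $\tau>0$. Since $w>w\circ\sigma$ in $H$, the equality $V(\Lambda^H)=V(\Lambda)$ shows that $\sigma(\Lambda\setminus H)\subset\Lambda$ up to a null set.

Let $K_0$ be the support of the measure $\chi_\Lambda\,dx$. Then $\sigma(K_0\setminus H)\subset K_0$, and $\zeta=\zeta_{K_0}$ by Proposition 2.4. Lemma 3.1 yields $\zeta\ge\zeta\circ\sigma$ in $H$.

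On the open set $\{d<0\}\subset H$ we have $\varphi<1$. Therefore $-\Delta d\ge\zeta-\zeta\circ\sigma\ge0$ there. Since $d$ vanishes on the boundary of this set and at infinity, the set is empty.

Any two points $(y,z)$ and $(y',z)$ with $|y|<|y'|$ are exchanged by such a reflection. Hence $\varphi$ is radial and nonincreasing in $y$. So is $\zeta=\zeta_\Lambda$.

*The variable $z$.* Let $H=\{z>\tau\}$. We claim that $d$ does not change sign. The sets
$$O:=H\setminus(\Lambda\cap\sigma\Lambda),\qquad O':=H\setminus(\Lambda\cup\sigma\Lambda)$$
are connected, since one can increase $r$ without leaving them. The function $h\ge0$ is superharmonic in $O$, because $\tilde\zeta\circ\sigma$ is harmonic there. There are two cases.

Suppose that $h\equiv0$ in $O$. Then the harmonic function $\tilde\zeta\circ\sigma$ equals $w$ a.e. on $O\setminus O'$, so this set is null. Lemma 3.2 gives $f^H=f^H\circ\sigma$ a.e. Hence $f=f\circ\sigma$ and $d\equiv0$.

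Suppose that $h>0$ in $O$. Then $\nu(O)=0$. By (3.1) and Lemma 3.2, $-\Delta|d|=h>0$ in $O'$, so $|d|>0$ in $O'$. On $O\setminus O'$ exactly one of $\varphi$ and $\varphi\circ\sigma$ equals $1$, so $d\ne0$ there too. Thus $d$ has one sign in $O$, and it vanishes in $H\setminus O$. The claim follows.

The set of $\tau$ for which $d\ge0$ and the set of $\tau$ for which $d\le0$ are closed and cover $\mathbf R$. Both are nonempty, since $\Lambda$ is compact. They therefore intersect, and after a translation $\varphi$ is even in $z$.

If $d\ge0$ for some $\tau>0$, then $\varphi(y,z)\ge\varphi(y,z-2\tau)$ for all $z>\tau$. This is impossible, because $\varphi$ is positive and tends to zero. Hence $\varphi$ is nonincreasing in $|z|$. Lemma 3.1 gives the same property for $\zeta=\zeta_\Lambda$. ∎

## 4 Regularity of the profile

The function $u:=1-\varphi$ solves the obstacle problem
$$u\ge0,\qquad\Delta u=\zeta\chi_{\{u>0\}}. \tag{4.1}$$
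We use two known results for $u\ge0$ with $\Delta u=g\chi_{\{u>0\}}$, where $g$ is positive and Hölder continuous.

(R1) Every free boundary point is regular or singular [7, 3]. Near a regular point, $\{u=0\}$ is one side of a $C^{1,\beta}$ hypersurface. At a singular point, $\{u=0\}$ has density zero, and the quadratic blow-ups of $u$ are quadratic forms.

(R2) Suppose that the free boundary is $C^1$, that $u$ is $C^2$ up to it, and that $g\in C^{j,\beta}$ with $j\ge1$. Then the free boundary is $C^{j+1,\beta}$ [11], [9, Chapter 2].

**Proposition 4.1.** We have $\Lambda=\{|z|\le\ell,\ r\le\rho(z)\}$, where $\rho$ satisfies Theorem 1.2(a) and $\rho(\pm\ell)=0$. Away from the axis, $\zeta$ is smooth up to $\partial\Lambda$ from outside and equals $w$ there.

*Proof.* Let $x_0=(y_0,z_0)\in\partial\Lambda$ with $r_0=|y_0|>0$. By Proposition 3.3,
$$\{r\le r_0,\ |z|\le|z_0|\}\subset\Lambda. \tag{4.2}$$
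In particular $\Lambda\cap B_s(x_0)$ contains a four-dimensional disc of radius $s/4$ for $s<r_0$. So $\Lambda$ satisfies a capacity density condition, locally uniformly off the axis. The boundary estimate for harmonic functions [10, Chapter 6] shows that $\zeta$ is locally Hölder continuous off the axis. Thus (R1) applies to (4.1).

If $z_0\ne0$, then (4.2) shows that $\Lambda$ has positive density at $x_0$. So $x_0$ is regular.

Next let $R:=\max_\Lambda r$ and $x_0=(Re_1,0)$. In the connected set $\{y_1>0\}\setminus\Lambda$ we have
$$\partial_1u\ge0,\qquad\Delta\partial_1u=\partial_1\zeta\le0,\qquad\partial_1u\not\equiv0. \tag{4.3}$$
This set contains the half-space $\{y_1>R\}$. Hopf's lemma gives $u(x_0+se_1)\ge cs^2$ for small $s>0$, whereas $u(x_0-se_1)=0$. No blow-up at $x_0$ is a quadratic form, so $x_0$ is regular.

In particular $\Lambda$ contains points near $x_0$ with $z\neq0$. By monotonicity, the points with $z=0$ and $r<R$ are interior to $\Lambda$. Hence all points of $\partial\Lambda$ off the axis are regular.

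Suppose that $\partial\Lambda$ is $C^{j,\beta}$ off the axis, with $j\geq1$. Schauder estimates give $\zeta\in C^{j,\beta}$ up to the boundary. The derivatives $\partial_iu$ vanish on the boundary and have locally bounded Laplacian, so $u$ is $C^2$ up to the boundary. We apply (R2) with $g$ a $C^{j,\beta}$ extension of $\zeta|_{\Lambda^c}$. By induction, $\partial\Lambda$ is $C^\infty$ off the axis.

On this surface $D^2u=\zeta\,n\otimes n$, where $n$ is the outward normal to $\Lambda$. Hopf's lemma and (4.3) give $n_r>0$. The same argument for $\partial_zu$ in $\{z>0\}\setminus\Lambda$ gives $n_z>0$ for $z>0$. So the surface is a smooth graph $r=\rho(z)$ over an interval $(-\ell,\ell)$, and $\rho'<0$ on $(0,\ell)$. Also $\rho(z)\to0$ as $z\to\ell$, since a flat cap would have $n_r=0$.

It remains to exclude a segment of the axis in $\Lambda\cap\{z>\ell\}$. In this half-space $\zeta=\zeta_{K_0}$ is harmonic and $\Delta u=\zeta$, so $u$ is analytic. If $u$ vanished on a segment of the axis, it would vanish on the whole half-axis. This contradicts $u\to1$ at infinity. ∎

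## 5 Tensor representation of the shape derivative at the ends

We move the origin to the upper end of $\Lambda$, so that $u(0)=0$ and $\Lambda\subset\{z\le0\}$. For $s>0$ put
$$u_s(x):=s^{-1}u(sx),\qquad\zeta_s(x):=s\,\zeta(sx).$$
Then $0\le\Delta u_s\le\zeta_s\le w$. A *blow-up* is a locally uniform limit of $u_{s_j}$ with $s_j\to0$.

### 5.1 Growth and nondegeneracy

**Lemma 5.1.** The family $(u_s)$ is bounded in $W^{2,3}_{\rm loc}(\mathbf R^5)$. No blow-up is identically zero.

*Proof.* On a fixed ball, $\Delta u_s$ is bounded in $L^3$. Since $3>5/2$, the potential $P_s$ of its restriction to this ball is uniformly bounded. The function $u_s+P_s$ is nonnegative and harmonic in the ball, and it is bounded at the origin. Harnack's inequality and $L^3$ elliptic estimates give the first claim.

The second claim follows from the cut-off argument of Alt and Caffarelli [1]. Suppose that $u_{s_j}\to0$. Since $\Delta u_{s_j}\ge0$, the Laplacians tend to zero in $L^1_{\rm loc}$, hence in $L^2_{\rm loc}$. So $u_{s_j}\to0$ in $H^2_{\rm loc}$.

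Take $\psi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1/2}$, and put $\tilde\varphi:=1-(1-\psi(\cdot/s_j))u$. The set $\{\tilde\varphi=1\}$ contains $\Lambda$ and the half-ball $B_{s_j/2}\cap\{z>0\}$. Therefore
$$E(\tilde\varphi)\le E(\varphi)+o(s_j^3),\qquad V(\{\tilde\varphi=1\})\ge V(\Lambda)+cs_j^3 .$$
This contradicts Corollary 2.5 for large $j$. ∎

### 5.2 Distributed shape derivative

Write $x=e^t\omega$ with $\omega\in S^4$, and $u=e^tU(t,\omega)$. Let $\nabla_S$ and $\Delta_S$ act on $S^4$, and let $\langle\cdot\rangle$ denote integration over $S^4$. Then
$$\Delta u=e^{-t}Z,\qquad Z:=U_{tt}+5U_t+4U+\Delta_SU .$$
Also $w^2=e^{-2t}b(\omega)$ with $b\in L^1(S^4)$. Lemma 5.1 gives
$$\sup_{T\le1}\|U\|_{H^2((T-1,T)\times S^4)}<\infty. \tag{5.1}$$

For $\eta\in C_c^\infty(\mathbf R)$ and small $\varepsilon$, we deform the state and the body radially:
$$\varphi_\varepsilon:=1-e^tU(t+\varepsilon\eta(t),\omega),\qquad\Lambda_\varepsilon:=\{\varphi_\varepsilon=1\}.$$

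**Proposition 5.2 (distributed shape derivative).** With $\xi:=e^{3t}\eta$, we have
$$\frac d{d\varepsilon}\big(E(\varphi_\varepsilon)-V(\Lambda_\varepsilon)\big)\Big|_{\varepsilon=0}=\int_{\mathbf R}\mathbf S_2\,\xi''+\mathbf S_1\,\xi'+\mathbf S_0\,\xi\;dt=0, \tag{5.2}$$
where
$$\begin{aligned}\mathbf S_2&=2\langle ZU_t\rangle,\\ \mathbf S_1&=\langle4ZU_{tt}-2ZU_t-Z^2-b\chi_{\{U>0\}}\rangle,\\ \mathbf S_0&=-12\langle Z(U_{tt}+U_t)\rangle .\end{aligned}$$

*Proof.* Fix an interval $I$ containing the support of $\eta$ in its interior. Up to a constant, $E(\varphi)-V(\Lambda)$ equals
$$\int_I e^{3t}\langle Z^2+b\chi_{\{U>0\}}\rangle\,dt .$$
In the corresponding integral for $\varphi_\varepsilon$ we take $t+\varepsilon\eta(t)$ as the new variable. This fixes $U$ and the set $\{U>0\}$, and moves all dependence on $\varepsilon$ into smooth coefficients. In particular $E(\varphi_\varepsilon)$ and $V(\Lambda_\varepsilon)$ are differentiable in $\varepsilon$.

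To first order, the weight $e^{3t}$ becomes $e^{3t}-\varepsilon\xi'$, and $Z$ becomes
$$Z+\varepsilon\big(2\eta'U_{tt}+(\eta''+5\eta')U_t\big).$$
Substituting
$$e^{3t}\eta'=\xi'-3\xi,\qquad e^{3t}(\eta''+5\eta')=\xi''-\xi'-6\xi$$
gives the first equality in (5.2).

By Corollary 2.5, $E(\varphi_\varepsilon)^3-\kappa V(\Lambda_\varepsilon)$ is minimal at $\varepsilon=0$. By (2.3), $\kappa=3E(\varphi)^2$. Hence the derivatives of $E$ and $V$ at $\varepsilon=0$ are equal. ∎

**Remark 5.3.** Formula (5.2) is a tensor representation of order two in the sense of [14], for radial deformations. It uses only $U\in H^2_{\rm loc}$. The equilibrium equation for the tensors is $\mathbf S_2''-\mathbf S_1'+\mathbf S_0=0$. Its terms are controlled at all scales by (5.1), although we have no estimate for the boundary near the end.

**Corollary 5.4.** Every blow-up is homogeneous of degree one.

*Proof.* Expanding $Z$ and integrating by parts on the sphere, we find, in the sense of distributions,
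$$\langle Z(U_{tt}+U_t)\rangle=\langle U_{tt}^2+U_t^2+|\nabla_SU_t|^2\rangle+B',$$
where
$$B:=\big\langle3U_t^2+4UU_t+2U^2-\nabla_SU\cdot\nabla_SU_t-\tfrac12|\nabla_SU|^2\big\rangle .$$
The identity is immediate for smooth $U$ and extends to $H^2_{\rm loc}$ by approximation. Thus (5.2) becomes
$$12\int\xi\,\langle U_{tt}^2+U_t^2+|\nabla_SU_t|^2\rangle\,dt=\int\mathbf S_2\,\xi''+(\mathbf S_1+12B)\,\xi'\;dt. \tag{5.3}$$
In other words, $\mathbf S_2'-\mathbf S_1-12B$ is nondecreasing.

Choose $\xi\ge0$ equal to $1$ on $[-T,0]$ and supported in $[-T-1,1]$, with $\xi'$ and $\xi''$ bounded independently of $T$. By (5.1), the right-hand side of (5.3) is bounded independently of $T$. Hence
$$\int_{-\infty}^0\langle U_t^2\rangle\,dt<\infty .$$
Since $u_s=e^tU(t+\log s,\omega)$, every blow-up has the form $e^tU_0(\omega)$. ∎

### 5.3 The angle

**Proposition 5.5.** We have $\rho(\ell-s)/s\to\sqrt3$ as $s\searrow0$.

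*Proof.* Let $s_j\to0$. Along a subsequence we have three convergences.

- By Lemma 5.1, $u_{s_j}$ converges to a blow-up $u_0\not\equiv0$.
- The superharmonic functions $\zeta_{s_j}\le w$ converge in $L^3_{\rm loc}$ to a superharmonic function $\zeta_0\le w$.
- The rescaled profiles are monotone on bounded sets. By Helly's theorem they converge pointwise to a monotone profile with values in $[0,\infty]$.

Let $\Lambda_0\subset\{z\le0\}$ be the set defined by the limit profile. Then $u_0=0$ a.e. on $\Lambda_0$, and $\Delta u_0=\zeta_0\chi_{\Lambda_0^c}$.

If $\zeta_0\equiv0$, then $u_0$ is nonnegative and harmonic with $u_0(0)=0$, so $u_0\equiv0$. Therefore $\zeta_0>0$, and $\Lambda_0=\{\Delta u_0=0\}$ up to a null set. By Corollary 5.4 this set is invariant under dilations. Since its profile is monotone, it is a circular cone $\{\vartheta\ge\vartheta_0\}$. Here $\vartheta$ is the angle with the positive $z$-axis, and $\pi/2\le\vartheta_0\le\pi$.

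Compact subsets of $\{\vartheta<\vartheta_0\}$ are eventually disjoint from $s_j^{-1}\Lambda$, by monotonicity of the profiles. So $\zeta_0=\Delta u_0$ is harmonic in $\{\vartheta<\vartheta_0\}$. It is also axisymmetric and homogeneous of degree $-1$.

In each degree, the axisymmetric homogeneous harmonic functions that are regular on the positive axis form a one-dimensional space. Indeed, they are the solutions of a Gegenbauer equation that are bounded at a singular endpoint. In $\mathbf R^5$ we have
$$\Delta\frac1{|x|+z}=0,\qquad\Delta\frac{|x|^2}{|x|+z}=\frac6{|x|+z}.$$
Consequently, for some $A>0$ and $\alpha\in\mathbf R$,
$$\zeta_0=\frac A{|x|+z},\qquad u_0=\frac{A|x|}6\Big(\frac1{1+\cos\vartheta}+\alpha\cos\vartheta\Big)\qquad\text{for }\vartheta<\vartheta_0 .$$

The bound $\zeta_0\le w$ reads $A\tan(\vartheta/2)\le1$, so $\vartheta_0<\pi$. Off the axis $\Delta u_0$ is locally bounded, so $u_0$ is $C^1$. Hence $u_0$ and its gradient vanish on $\{\vartheta=\vartheta_0\}$. With $c_0:=\cos\vartheta_0$, this means
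$$\frac1{1+c_0}+\alpha c_0=0,\qquad\alpha=\frac1{(1+c_0)^2}.$$
It follows that $c_0=-1/2$.

Thus $\Lambda_0$ is the cone of half-angle $\pi/3$, whatever the sequence $(s_j)$. Monotone functions that converge a.e. to a continuous function converge at every interior point. Hence $\rho(\ell-s)/s\to\tan(\pi/3)=\sqrt3$. ∎

## 6 Application to the minimum drag problem

*Proof of Theorem 1.2.* Let $K$ be a body of revolution, and let $m,N,V$ refer to $\mu_{\widetilde K}$ and $\widetilde K$. Lemmas 1.4 and 2.3 give
$$4\pi\mathcal D(K)\ge\frac{m^2}{N-V}\ge(\kappa\pi|K|)^{1/3}. \tag{6.1}$$

By Proposition 2.2 there is a normalized maximizer. Let $\varphi$ and $\Lambda$ be given by Proposition 2.4, centered as in Proposition 3.3. By Proposition 4.1, $\Lambda$ is the five-dimensional lift of a body of revolution $K^*$ satisfying (a).

For $\lambda>1$ the set $\Lambda$ lies in the interior of $\lambda\Lambda$. So $\varphi(\cdot/\lambda)$ is admissible in Lemma 1.4, and $4\pi\mathcal D(K^*)\le\lambda E(\varphi)$. Letting $\lambda\searrow1$ and using (2.3), we see that $K^*$ gives equality in (6.1). Its dilates are therefore minimizers for every volume. The same argument shows that $v_\varphi$ is the Stokes velocity of $K^*$.

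In the fluid, $|\operatorname{curl}v_\varphi|=r\zeta/2$. This equals $1/2$ on the surface away from the ends. It is smaller in the fluid, because $w-\zeta$ is nonnegative and strictly superharmonic there. By (2.3), $\mathcal D(K^*)/(3|K^*|)=1/4$. This proves (b), which is invariant under dilations. Property (c) follows from Proposition 5.5 and symmetry.

Finally, let $K$ be any minimizer. Then equality holds in (6.1). By Lemma 2.3(a), $\mu_{\widetilde K}$ attains $M$ and $N=4V(\widetilde K)$. After dilating $K$, we may assume that this maximizer is normalized.

Let $\Lambda$ be the set associated with it by Proposition 2.4. The potential $\zeta_{\widetilde K}$ equals $w$ a.e. on $\widetilde K$ and is harmonic outside $\Lambda$. Hence $|\widetilde K\setminus\Lambda|=0$. Since $V(\Lambda)=N/4=V(\widetilde K)$, the two sets coincide up to a null set. The preceding argument applies to this $\Lambda$ and completes the proof. ∎

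**Remark 6.1.** The proof also identifies the optimal constant:
$$\min_K\frac{\mathcal D(K)^3}{|K|}=\frac4{27\pi^2M^2}.$$
Every nonzero measure in $\mathcal P$ therefore gives an upper bound for the minimum drag, without solving a Stokes problem.
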